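\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\usepackage{microtype}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Nscg}{N_{\mathrm{scg}}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\length}{length}

\title{Simple closed geodesics on spheres:\\ finiteness in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

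\begin{abstract}
For every $n\geq3$ we construct smooth Riemannian metrics on $S^n$, arbitrarily close to the round one, with exactly $n(n+1)/2$ simple closed geodesics. Every other geodesic ray crosses itself. Thus the recently established existence of infinitely many closed geodesics has no counterpart for simple ones, although crossings in these dimensions disappear under generic perturbation. The proof combines averaging on the space of great circles with microscopic modifications of the metric, which force every other geodesic to spend two consecutive revolutions in a surface.
\end{abstract}

\section{Introduction}

Every Riemannian two-sphere has three simple closed geodesics, by the theorem of Lusternik and Schnirelmann \cite{LS,Grayson}, and nearly round ellipsoids have no more. Ballmann \cite{Ballmann} treated the other closed surfaces, and Freitas and Miranda \cite{FM} recently showed that the optimal number for the Klein bottle is four. All these surfaces have infinitely many closed geodesics; for the sphere this is due to Bangert and Franks \cite{Bangert,Franks}. The simple ones can be scarce because a long curve in a surface has little room to avoid itself.

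In dimension at least three, the known results point the other way. Every Riemannian sphere has infinitely many closed geodesics \cite{OpenAI}, and so does every simply connected closed manifold \cite{Wang}. Rademacher \cite{Rademacher} proved that for a generic metric all closed geodesics are simple, and that on a simply connected manifold their number grows exponentially for $C^2$-generic metrics. Luo and Markovi\'c \cite{LM} found infinitely many simple closed geodesics in every closed hyperbolic manifold. For individual metrics on $S^n$, Ballmann, Thorbergsson and Ziller \cite{BTZ} proved that sectional curvature in $[1/4,1]$ gives at least
\[
 g(n)=2n-s-1\qquad(n=2^k+s,\quad 0\leq s<2^k)
\]
simple closed geodesics, and at least $n(n+1)/2$ if the short closed geodesics are nondegenerate. It is natural to ask whether the true number is always infinite. To our knowledge, no closed Riemannian manifold of dimension at least three was known on which it is finite.

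\begin{definition}
A geodesic \emph{crosses itself} if it passes twice through a point with different tangent lines. We write $\Nscg(M,g)$ for the number of embedded circles in $M$ that are geodesics of $g$.
\end{definition}

The following example shows how crossings can occur on an open set of geodesics in any dimension.

\begin{example}\label{ex:revolution}
Let $\varrho$ be the latitude on $S^n$ and consider, for small $\eps>0$, the metric
\[
 (1+\eps\cos^2\varrho)^2d\varrho^2+\cos^2\varrho\,g_{S^{n-1}}.
\]
Each geodesic lies in a totally geodesic two-sphere through the poles. Unless it is a meridian or lies in the equator, its longitude advances by slightly more than $2\pi$ during one oscillation in latitude. By symmetry, its two points at longitude $\pm\pi$ from a turning point coincide, and it crosses itself there. However, the meridians and the equatorial circles form continuous families of simple closed geodesics. A generic perturbation breaks up these families, but it also destroys every crossing on a closed geodesic.
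\end{example}

We show that the families can be broken up while the crossings are kept.

\begin{theorem}\label{thm:main}
Let $n\geq3$. Every $C^\infty$ neighborhood of the round metric on $S^n$ contains a smooth Riemannian metric $g$ with the following property. There are $n(n+1)/2$ disjoint great circles that are geodesics of $g$, and every geodesic ray not contained in one of them crosses itself. In particular,
\[
 \Nscg(S^n,g)=\frac{n(n+1)}2 .
\]
\end{theorem}

\begin{corollary}\label{cor:main}
For $n\geq3$, the optimal lower bound for the number of simple closed geodesics on a $1/4$-pinched $n$-sphere is finite:
\[
 g(n)\leq\min_g\Nscg(S^n,g)\leq\frac{n(n+1)}2 .
\]
\end{corollary}

We do not determine this minimum. Nor do we decide whether some metric, far from the round one, has no simple closed geodesic at all; this problem is open \cite{DP}.

A geodesic of a nearly round metric is a slowly drifting great circle. We arrange that the drift always brings it to a position along which the metric is exactly round, apart from lenses that do not deflect it. There we cancel the holonomy and insert a tiny piece of a sphere of revolution, which produces a crossing as in Example~\ref{ex:revolution}. The main difficulty is to do this without creating new rest points of the drift.

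Several ingredients are classical. The averaging principle is that of Moser and Weinstein \cite{Moser,Weinstein}. The lenses come from the Abel transform, as do the Zoll surfaces of revolution \cite[Chapter~4]{Besse}; see \cite{Bialy} for related invisible metrics. Concentrating curvature near a set of codimension two goes back to Regge \cite{Regge}. Our families of discs resemble scatterers with finite horizon, and our needles, which act only in a prescribed direction, recall Falconer's digital sundial \cite{Falconer}.

Section~\ref{sec:framework} collects the local tools. Section~\ref{sec:averaged} constructs a drift with $n(n+1)/2$ rest points. Section~\ref{sec:exclusion} inserts the crossings and proves Theorem~\ref{thm:main}.

\section{The perturbative framework}\label{sec:framework}

Put $m=n-1$ and let $g_0$ be the round metric. A \emph{great sphere} has dimension $m$ unless stated otherwise. We write $a\lesssim b$ if $a$ is at most a constant times $b$, and $a\asymp b$ if also $b\lesssim a$.

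\subsection{The averaged flow}

Set $u\wedge u'=uu'^T-u'u^T\in\mathfrak{so}(n+1)$. The oriented great circle with unit tangent $v$ at $x$ is identified with $C=v\wedge x$. With $\langle\xi,\xi'\rangle=\frac12\operatorname{tr}\xi^T\xi'$ we have $\langle\xi,C\rangle=\langle\xi x,v\rangle$. These circles form a manifold $\G$ of dimension $2m$. Its tangent vectors are normal Jacobi fields, and its symplectic form is $\langle Y,Z'\rangle-\langle Y',Z\rangle$. Primes denote derivatives along a circle, and dots denote derivatives of curves in $\G$.

A \emph{perturbation} is a smooth family $g_\eps=g_0+2\eps h+O(\eps^2)$, and $h$ is its \emph{variation}. Put
\[
 J_h(C)=\oint_Ch(v,v),
\]
and let $X_h$ be the Hamiltonian vector field of $J_h$. With the appropriate sign convention, first-order averaging \cite{Moser,Weinstein} says the following. A $g_\eps$-geodesic tangent to $C$ is tangent, one revolution later, to
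\begin{equation}\label{eq:averaging}
 C+\eps X_h(C)+O\bigl(\|g_\eps-g_0\|_{C^2}^2+\|g_\eps-g_0-2\eps h\|_{C^1}\bigr),
\end{equation}
where the norms are taken near that revolution. Note that $J_h$ is unchanged if we add a Lie derivative of $g_0$ to $h$, or move part of $h$ by the antipodal map.

\subsection{Sheets}

For a function $\chi$ and a map $\xi$ with values in $\mathfrak{so}(n+1)$, let $[\xi\,d\chi]$ be the tensor $v\mapsto d\chi(v)\langle\xi(x)x,v\rangle$. Its function $J$ is $\oint_C\langle\xi,C\rangle\,d\chi$. If $Z$ is a Jacobi field and $\delta C$ is the corresponding variation of $C$, Cartan's formula gives
\begin{equation}\label{eq:variation}
 dJ(Z)=\oint\langle\xi,\delta C\rangle\,d\chi
 +\oint\Bigl(\langle d\xi(Z),C\rangle\,d\chi(v)-\langle d\xi(v),C\rangle\,d\chi(Z)\Bigr).
\end{equation}

Fix a smooth nondecreasing function $\chi_0$, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$, whose derivative is even. Let $c$ be a function on the great sphere with unit normal $N$. Extend it to be positively homogeneous of degree one and constant in the direction $N$.

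\begin{definition}
The \emph{sheet} with \emph{amplitude} $c$ and \emph{thickness} $b$ is $[\xi\,d\chi]$, where
\[
 \xi=N\wedge\nabla c,\qquad \chi=\chi_0(\langle x,N\rangle/b).
\]
We allow $b$ to be a positive function with small gradient. The corresponding \emph{ideal sheet} is the function $J^0(C)=(c(x)+c(-x))\sin\iota$, where $C$ crosses the great sphere at $\pm x$ at the angle $\iota$.
\end{definition}

If $c$ is linear, then $\xi$ is constant. If $c$ and $b$ are constant, then the sheet is $c\,d\chi\,d\varrho$, where $\varrho$ is the latitude with pole $N$; this tensor is rotationally symmetric.

\begin{lemma}\label{lem:sheet}
A sheet $h$ satisfies
\begin{equation}\label{eq:sheet}
 |\nabla J_h(C)|\lesssim\|c\|_{C^1}\oint_C|d\chi|+\|c\|_{C^2}\length(C\cap\supp h).
\end{equation}
If $C$ crosses at an angle $\iota$ much larger than $b$ and $|\nabla b|$, then $|\nabla J_h-\nabla J^0|\lesssim\|c\|_{C^2}\,b/\iota$. All norms are taken near $C$.
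\end{lemma}

\begin{proof}
By homogeneity $\nabla^2c(x)x=0$, so $\langle d\xi(u),C\rangle=-\langle x,N\rangle\nabla^2c(u,v)$. This is $O(b\|c\|_{C^2})$ on the support, whereas $|d\chi|\lesssim1/b$. Hence \eqref{eq:variation} gives \eqref{eq:sheet}. For a transverse circle, the length in the support is $O(b/\iota)$, and the first integral in \eqref{eq:variation} is $\langle\xi(x)-\xi(-x),\delta C\rangle$ up to the stated error, where $x$ is the upward crossing. This expression is the derivative of $J^0(C)=c(CN)+c(-CN)$.
\end{proof}

For constant thickness we have $\oint_C|d\chi|\leq4$ on every circle.

\subsection{Lenses}

\begin{lemma}\label{lem:lens}
Let $0<a<s<\pi/4$ and $d\in\R$. There is a perturbation, supported in a given ball of radius $s$, such that a geodesic entering along a great circle at distance at most $a$ from the center leaves along the same great circle. Its variation $h$ satisfies $J_h=d$ on these circles. For $a=s/2$ one can take $\|h\|_{C^l}\lesssim|d|s^{-l-1}$.
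\end{lemma}

\begin{proof}
Let $\varrho$ be the distance to the center, and consider
\[
 (1+\eps\psi)^2d\varrho^2+\sin^2\varrho\,g_{S^m},
 \qquad\psi=2\Phi(\sin^2\varrho)\sin^2\varrho\cos\varrho .
\]
This metric is smooth if $\Phi$ is. A geodesic with Clairaut constant $e$ sweeps a polar angle that exceeds the round one by exactly $2\eps e\,I(e^2)$, where
\[
 I(t)=\int_t^\infty\frac{\Phi(u)\,du}{\sqrt{u-t}} .
\]
Moreover $dJ_h/de=-2eI(e^2)$. The Abel transform $\Phi\mapsto I$ is a bijection of the smooth functions with compact support in $[0,\sin^2s)$. Choose $I$ supported in $(\sin^2a,\sin^2s)$ with integral $d$. The last assertion follows by scaling.
\end{proof}

We call this perturbation a \emph{lens} with \emph{delay} $d$. Its \emph{core} is the ball of radius $a$.

\subsection{Grafting and holonomy}

We call $g_\eps$ \emph{round} on a set if it has constant curvature one there for all small $\eps$. On a ball where it is round, it has developing maps $D_\eps$ into $(S^n,g_0)$, depending smoothly on $\eps$, with $D_0$ the identity.

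Let $\bar g_\eps$ be a perturbation with variation $\bar h$. Let $W_\eps=\exp(\eps F)+O(\eps^2)$ be a map from the ball to $SO(n+1)$, and put $\Psi_\eps(x)=W_\eps(x)D_\eps(x)$. Suppose that a tensor $h'$ agrees with $\bar h(v,v)+\langle dF(v)x,v\rangle$ on the support of a cutoff $\varphi$ in the ball. Then
\begin{equation}\label{eq:graft}
 (1-\varphi)(g_\eps+2\eps h')+\varphi\,\Psi_\eps^*\bar g_\eps
\end{equation}
has variation $h+h'$, and it is locally isometric to $\bar g_\eps$ where $\varphi=1$. We say that $h'$ has been \emph{grafted}. Grafts in disjoint balls can be made simultaneously. If $\bar g_\eps=g_0$, the new metric is round where $\varphi=1$, and nothing changes where $W_\eps$ is locally constant.

Suppose that $g_\eps$ is round on a tube about $C$, and that its variation is a sum of tensors $[\xi_jd\chi_j]$ with $\xi_jd\chi_j$ closed on the tube. If $dF=\sum\xi_jd\chi_j$, then $\exp(\eps F(x))x$ is a developing map to first order. So the holonomy of the tube is
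\begin{equation}\label{eq:holonomy}
 \exp\bigl(\eps\xi+O(\eps^2)\bigr),\qquad\xi=\xi(C)=\sum_j\oint_C\xi_j\,d\chi_j .
\end{equation}
On nearby circles $J_h=\langle\xi,\cdot\rangle$, and the Jacobi field $X_h(C)$ is, up to sign, the normal component of $\xi x$.

\subsection{Families of discs}

A \emph{$\beta$-curve} is a Lipschitz curve whose velocity differs from a fixed vector $e\neq0$ by at most $\beta|e|$. On a sphere we use this notion only for very short curves, in normal coordinates.

\begin{lemma}\label{lem:discs}
Given $\Lambda\geq10$, there are $\beta,\kappa\in(0,1/100)$ and $L$ with the following property. Let $U$ be open in $S^m$, $\R P^m$ or $\R^m$. Let $s>0$ be a $\beta$-Lipschitz function on $U$ with $s\leq\beta\min(1,\operatorname{dist}(\cdot,\partial U))$. There is a family of black and white discs, of radius $s$ evaluated at their centers, with centers at least $\Lambda s$ apart, such that:
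\begin{itemize}
\item[(a)] every $\beta$-curve of length $Ls$ passes within $s/10$ of a center of each color.
\end{itemize}
For each $j$, every disc contains $2^j$ families of discs of radius $\kappa^js$, said to be of generation $j$, with all centers at least $\Lambda\kappa^js$ apart, such that:
\begin{itemize}
\item[(b)] a $\beta$-curve that crosses the disc within $s/10$ of its center passes within $\kappa^js/10$ of a center of each family;
\item[(c)] a $\beta$-curve of length $l\geq s$ has length $O(2^{-j}l)$ inside the discs of generation $j$.
\end{itemize}
\end{lemma}

\begin{proof}
Measure lengths in units of $s$. For small $\beta$ the geometry is nearly Euclidean at scale $L$. Take a maximal $1/100$-separated set. Independently and with equal probabilities, mark each point black, mark it white, or leave it unmarked. Keep a marked point if no other marked point lies within $2\Lambda$.

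Consider a segment of length between $L/2$ and $2L$ joining two points of the set. The probability that it fails to pass within $1/20$ of a kept point of each color decays exponentially in $L$, because distant parts of the segment behave independently. This event is independent of all but polynomially many others. The Lov\'asz local lemma \cite{EL} says that events of probability at most $P$, each independent of all but $D$ others, can be avoided simultaneously if $4PD\leq1$. It applies for large $L$, and extends to our countable family by compactness. For $\beta$ small compared with $1/L$, a $\beta$-curve of length $L$ stays within $1/20$ of such a segment. This proves (a).

Take $\kappa$ small compared with $1/L$. Inside each disc, retain those discs of a family with radius $\kappa s$ that are contained in it, and iterate. Sequences of colors define the families in (b). Since the centers are $\Lambda$ radii apart, each generation at least halves the greatest length that a $\beta$-curve can spend in the descendants of one disc. This gives (c).
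\end{proof}

\section{The averaged system}\label{sec:averaged}

In this section we construct a perturbation made of lenses and finitely many sheets, and describe its averaged flow.

\subsection{The critical circles}

Let $f$ be a quadratic form on $\R^{n+1}$ with distinct eigenvalues. Then $J_{fg_0}$ is $\pi$ times the trace of $f$ on the plane of $C$. It is a Morse function whose critical points are the $n(n+1)/2$ coordinate circles, with both orientations. Tensors supported near a short arc of one circle realize every differential at that circle, so a small change moves the critical circles independently. As $n\geq3$, we obtain a tensor $h_1$ such that $J_{h_1}$ is a Morse function with \emph{disjoint} critical circles $\gamma_i$, $1\leq i\leq n(n+1)/2$. Let $\Gamma$ be their union.

Fix the following data.
\begin{itemize}
\item A great sphere $E$ transverse to the $\gamma_i$, and an open hemisphere $E^+\subset E$ containing a point $x_i$ of each $\gamma_i$. Put $E^-=-E^+$.
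\item A point $x_i'\in\gamma_i$ at distance $\pi/2$ from $x_i$, and the great sphere $E_i'$ orthogonal to $\gamma_i$ there. The points $\pm x_i,\pm x_i'$ are the \emph{base points}.
\item Small closed balls $B_i$ centered on $\gamma_i$ that avoid $E$, the base points and the other $\gamma_j$. The balls $\pm B_i$ are pairwise disjoint.
\item Finitely many great spheres of codimension two, called \emph{axes}, with angle functions $\vartheta_j$ about them. At each point, those $d\vartheta_j^2$ that are defined span the symmetric tensors. The axes include $\partial E^+$, one through each $x_i$, and one in each $E_i'$ through $x_i'$.
\end{itemize}

A circle near $\pm\gamma_i$ is determined by its crossing points $q\in E$ and $p\in E_i'$, written in normal coordinates at $x_i$ and $x_i'$. Put $r=\max(|q|,|p|)$. Choose $r_1$ so small that the circles with $r\leq4r_1$ are uniformly transverse to $E$ and $E_i'$, cross $E$ away from $\partial E^+$, meet the inner half of $B_i$, and avoid the other balls and critical circles. Extend $r$ continuously to $\G$, with values greater than $4r_1$ elsewhere.

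\begin{definition}
A circle $C$ is \emph{regular} for a vector field $X$ if it misses the axes, is not tangent to any $\partial B_i$, and the Jacobi field $X(C)$ has no zero.
\end{definition}

\begin{lemma}\label{lem:generic}
Let $J$ be smooth near a compact set $\mathcal C\subset\G$ on which its Hamiltonian field $X$ has no zero. Let $\mathcal P$ be a vector space of smooth functions. Suppose that at each $C\in\mathcal C$ the cotangent space is spanned by covectors $l$ such that $l(X)\neq0$ and, for all $j\geq1$, the power $l^j$ is the $j$-jet of an element of $\mathcal P$.

After adding an arbitrarily small element of $\mathcal P$ to $J$, the following holds. In any neighborhood of $\mathcal C$ there is a compact set $\mathcal K$ of regular circles, and there is $\delta>0$, such that every curve starting on $\mathcal C$ with $|\dot z-X(z)|\leq\delta$ reaches $\mathcal K$ within time $1$ and before leaving that neighborhood.
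\end{lemma}

\begin{proof}
To first order, adding $l^j$ changes the $j$th derivative of the orbit through $C$ by a nonzero multiple of the Hamiltonian vector of $l$, and leaves the lower derivatives unchanged. By compactness, a finite-dimensional subspace of $\mathcal P$ therefore makes the map from initial points and parameters to $k$-jets of orbits a submersion near $\mathcal C$.

The first two ways of failing to be regular define finitely many submanifolds of $\G$ of positive codimension. The third defines a submanifold of codimension $m-1\geq1$ in each punctured tangent space. The $k$-jets of curves that satisfy one of these conditions identically have codimension at least $k$. Take $k>2m$. By Sard's theorem, for almost every small parameter no orbit near $\mathcal C$ has such a jet. By Baire's theorem, every orbit arc near $\mathcal C$ then contains a regular circle. Regularity is open, so compactness and Gronwall's inequality give $\mathcal K$ and $\delta$.
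\end{proof}

The hypothesis holds at $C$ if $\mathcal P$ contains $J_h$ for all $h$ supported near some arc of $C$. Indeed, the covectors $Y\mapsto\langle Y(u),e\rangle$, with $u$ in the arc and $e$ normal, span the cotangent space, and so do those among them that do not vanish on $X$. Tensors that vanish to order $j$ along $C$ and concentrate at $u$ have $j$-jets converging to their $j$th powers. Since the $j$-jets of $\mathcal P$ form a closed subspace, these powers are attained.

Apply Lemma~\ref{lem:generic} to $\{r\geq r_1\}$, using tensors that vanish on a fixed small neighborhood of $\Gamma$. We keep the name $h_1$, and obtain $\mathcal K_1\subset\{r>r_1/2\}$ and $\delta_1$. Let $\iota_0>0$ be a lower bound for the angle with $E$ of the circles near $\mathcal K_1\cup\{r\leq4r_1\}$. Fix the constants of Lemma~\ref{lem:discs} for $\Lambda=10/\sin\iota_0$.

A circle in $\mathcal K_1$ is uniformly transverse to all great spheres containing an axis, and its Jacobi field is bounded away from zero. So we may decrease $\delta_1$ until the following holds near $\mathcal K_1$:
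\begin{equation}\label{eq:relative}
 \parbox{0.82\textwidth}{an error $\delta_1$ changes the values of the Jacobi field, and the velocities of the crossing points with these spheres, by less than $\beta/10$ times their size.}
\end{equation}

\subsection{Flattening the critical points}

We shall make infinitely many modifications near each base point. To keep the metric smooth, we first make the averaged function flat at the critical circles. Fix a smooth nondecreasing function $\alpha_0$, equal to $\exp(-\log^2t)$ near $0$ and to $1$ on $[1,\infty)$.

\begin{proposition}\label{prop:model}
There are lenses in the balls $B_i$, a smooth tensor $k$ vanishing near $\Gamma$ and near these balls, and amplitudes on $E$ and $E_i'$ supported near $x_i$ and $x_i'$, with the following properties. Let $J_2$ be the sum of the functions of the lenses, of $k$, and of the ideal sheets.
\begin{itemize}
\item[(a)] On $\{r\geq r_1/2\}$, the lenses and $k$ together give a function arbitrarily $C^1$-close to $J_{h_1}$. The amplitudes have arbitrarily small supports and uniformly bounded $C^2$ norms.
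\item[(b)] Every circle near $\mathcal K_1$ either misses $B_i$ or meets the core of its lens. The core contains the inner half of $B_i$.
\item[(c)] $J_2$ has no critical point in $\{0<r\leq2r_1\}$.
\item[(d)] Near $\gamma_i$,
\[
 J_2=\mathrm{const}+a_1V_1(q)+a_2V_2(p),\qquad V_j(y)=\alpha(|y|)Q_j(y).
\]
Here $a_j$ is smooth and equal to $1$ at $\gamma_i$, the quadratic form $Q_j$ is nondegenerate, and $\alpha(t)=\alpha_0(t/r_3)$ for some $r_3>0$.
\end{itemize}
\end{proposition}

\begin{proof}
Give the lens in $B_i$ the delay $J_{h_1}(\gamma_i)$ and a core so large that (b) holds. Let $k$ be $h_1$ minus the variations of the lenses. Then $J_k$ vanishes at $\gamma_i$ and has a nondegenerate critical point there. We modify $k$ near each $\gamma=\gamma_i$.

\medskip\noindent\textit{Step 1: A normal form.}
Use coordinates $x=(\gamma(u)+y)/\sqrt{1+|y|^2}$, with $y$ orthogonal to the plane of $\gamma$. Nearby great circles are the graphs $y=y_0\cos u+y_1\sin u$. Consider vector fields
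\[
 Z=\bigl(f_0+\langle f_1,y\rangle\bigr)\partial_u+(f_2+Sy)\cdot\partial_y
\]
with coefficients depending on $u$. Along $\gamma$, the components of $\frac12\mathcal L_Zg_0$ are $f_0'$, $\frac12(f_1+f_2')$ and the symmetric part of $S$. Since $J_k(\gamma)=0$, we can match those of $k$, with $f_2$ arbitrary. Matching also the part of $k_{uu}$ that is linear in $y$ prescribes $f_2''+f_2$. This equation is solvable because $dJ_k(\gamma)=0$. Subtracting $\frac12\mathcal L_Zg_0$, we may assume that
\begin{equation}\label{eq:weight}
 k=O(|y|),\qquad k_{uu}=O(|y|^2).
\end{equation}
For such a tensor, the quadratic part of $J_k$ is $\int\bigl(A(u)(y,y)+B(u)(y,y')\bigr)du$, with arbitrary bilinear forms $A$ and $B$. Every quadratic form in $(y_0,y_1)$ arises in this way.

\medskip\noindent\textit{Step 2: A slow deformation.}
Nondegenerate quadratic forms of a given index form a connected set. So there is a smooth path of tensors satisfying \eqref{eq:weight}, starting at $k$, along which the quadratic part stays nondegenerate and ends at a form $Q_1(q)+Q_2(p)$. Continue the path by interpolating linearly to the pair of ideal sheets on $E$ and $E_i'$ whose amplitudes are the appropriate multiples of $Q_1$ and $Q_2$. Let $\sigma\in[0,1]$ parametrize the whole path, and let $Q^\sigma$ be the quadratic part.

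Choose a function $\sigma(t)$, equal to $0$ for $t\geq r_*$ and to $1$ for $t\leq r_*e^{-M}$, with $|t\sigma'|+|t^2\sigma''|\lesssim1/M$. Replace the parameter by $\sigma(|y|)$ in the tensor, and by $\sigma(|q|)$ and $\sigma(|p|)$ in the amplitudes. For small $r$, the resulting function has gradient
\begin{equation}\label{eq:slow}
 \nabla Q^{\sigma(r)}+O(r/M+r^2).
\end{equation}
To see this, note that the integrand is $O(r|y|)$, so the terms in which $\sigma$ is differentiated are $O(r/M)$. Replacing $\sigma(|y|)$ by $\sigma(r)$ in the other terms costs $O(r/M)\int|\log(|y(u)|/r)|\,du=O(r/M)$. For the sheets the cost is $O(1/M)\,|q|\log(r/|q|)=O(r/M)$, and likewise for $p$.

Fix $M$ large. Then \eqref{eq:slow} is nonzero for $0<r\leq r'$, with $r'$ independent of $r_*$. The change in the tensor has bounded $C^1$ norm and is supported in a tube of radius $r_*$. A circle with $r\geq r'$ has length $O(r_*/r')$ in this tube. The amplitudes have bounded $C^2$ norm and $C^1$ norm $O(r_*)$. Taking $r_*$ small gives (a) and (c).

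\medskip\noindent\textit{Step 3: Flatness.}
Multiply the amplitudes by $\alpha(|q|)$ and $\alpha(|p|)$, with $r_3$ much smaller than $r_*e^{-M}$. This changes the gradient by $O(r_3)$, which is harmless outside the region where $\sigma=1$ along the whole circle. In that region (d) holds. Separating radial and tangential derivatives, and using $\alpha'\geq0$, we get $|\nabla V_j|\geq\alpha|\nabla Q_j|$. Since $|V_j|\lesssim|y|^2\alpha$, property (c) persists.

Finally, move the part of $k$ near the balls $B_i$ to their antipodal images. This changes neither $J_k$ nor the vanishing of $k$ near $\Gamma$.
\end{proof}

By (a) and \eqref{eq:sheet}, we may assume that the lenses and $k$ approximate $X_{h_1}$ within $\delta_1/10$ on $\{r\geq r_1/2\}$. We may also assume that sheets of constant thickness on $E$ and $E_i'$, with amplitudes having these supports and comparable $C^2$ norms, contribute less than $\delta_1/10$ in total.

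\subsection{The flow near a critical circle}

Let $X_2$ be the Hamiltonian field of $J_2$, and write $\alpha=\alpha(r)$. For small $|y|$,
\begin{equation}\label{eq:V}
 |y|\,\alpha(|y|)\lesssim|\nabla V_j|\lesssim|y|\,\alpha(|y|)\,\bigl|\log|y|\bigr|,
 \qquad
 |\nabla^2V_j|\lesssim\alpha(|y|)\log^2|y| .
\end{equation}
The level sets of $q$ and of $p$ are Lagrangian. Hence, for a fixed invertible matrix $P$, every curve near $\gamma_i$ with $|\dot z-X_2(z)|\leq r^2\alpha$ satisfies
\begin{equation}\label{eq:local}
 \dot q=P\nabla V_2(p)+O(r^{3/2}\alpha),\qquad
 \dot p=-P^T\nabla V_1(q)+O(r^{3/2}\alpha).
\end{equation}

Call a circle \emph{balanced} if $\alpha(|q|)$ and $\alpha(|p|)$ are both at least $r^{1/4}\alpha$. The formula for $\alpha$ then gives $|q|\asymp|p|\asymp r$. By \eqref{eq:V}, both main terms in \eqref{eq:local} have size at least a constant times $r^{5/4}\alpha$.

\begin{lemma}\label{lem:balanced}
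If $r_0$ is small, every solution of \eqref{eq:local} that stays in $\{0<r\leq4r_0\}$ for all $t\geq0$ passes through a balanced circle.
\end{lemma}

\begin{proof}
Otherwise, by connectedness and symmetry, we may assume that $\alpha(|q|)<r^{1/4}\alpha$ at all times, so that $r=|p|$. Let $r$ and $\alpha$ now denote the initial values. During the time $T/\alpha$, where $T$ is a large constant, $p$ moves by $O(r^{5/4}|\log r|)$. By \eqref{eq:V}, the vector $\nabla V_2(p)$ changes by $o(r\alpha)$. So $q$ moves by more than $3r$, which contradicts $|q|\leq|p|\leq2r$.
\end{proof}

Fix $r_0$ so small that, in addition, (d) holds and $k$ vanishes on the circles with $r\leq5r_0$. Apply Lemma~\ref{lem:generic} to $J_2$ on
\[
 \mathcal C_2=\{3r_0\leq r\leq r_1\}\cup\{\text{balanced circles with }r_0\leq r\leq4r_0\}.
\]
On the first set, use tensors that vanish near the balls and on the circles with $r\leq2r_0$. On the second, vary the two amplitudes away from the base points. The hypothesis holds there because the components of $dq$ and $dp$ span the cotangent space and $\dot q,\dot p\neq0$.

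We keep our notation. The change is so small that the preceding conclusions persist, except that $k$ now vanishes on the circles with $r\leq2r_0$ only. We obtain $\mathcal K_2\subset\{r_0/2<r<2r_1\}$ and $\delta_2$. Decrease $\delta_2$ so that \eqref{eq:relative} holds for $\delta_2$ near $\mathcal K_2$, and so that $\delta_2<r_0^2\alpha(r_0)/10$.

\subsection{Replacement by sheets}

Write $k=\sum f_j\,d\vartheta_j^2$, with $f_j$ supported in $\supp k$ and away from the $j$th axis. Consider one term $f\,d\vartheta^2$. For $\vartheta\in[0,\pi)$, let $J^0_\vartheta$ be the ideal sheet with amplitude $f|\nabla\vartheta|$ on the great sphere through the axis at the angle $\vartheta$. Along a circle that misses the axis, $\vartheta$ is monotone, and changing variables gives
\[
 J_{f\,d\vartheta^2}=\int_0^\pi J^0_\vartheta\,d\vartheta .
\]
The crossing point moves monotonically along the circle, so $\nabla J^0_\vartheta$ has uniformly bounded variation in $\vartheta$. A Riemann sum of step $\Delta$ therefore approximates the gradient within $O(\Delta)$.

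Give these finitely many sheets a small thickness $b$. A circle makes an angle less than $\sqrt b$ with at most one of them, unless the whole circle is near the axis and misses their supports. By Lemma~\ref{lem:sheet}, that one sheet contributes $O(\Delta)$, and the others have error $O(\sqrt b)$. Thus, by continuity, the total error on all circles is $O(\Delta)+o(1)$ as $b\to0$. Fix $\Delta$ so that the term $O(\Delta)$ is much smaller than $\delta_1$ and $\delta_2$. Together with the sheets on $E$ and $E_i'$, we now have $K$ sheets, numbered in any order.

There remain two small parameters, $\lambda_0$ and $\eps$, chosen in that order. Let $\lambda(t)$ be smooth and nondecreasing, with $\lambda(t)\asymp\min(t,\lambda_0)$ at the corresponding scale of derivatives, $\lambda(t)\leq\min(t,\lambda_0)$, and $\lambda(t)=\lambda_0$ for $t\geq2\lambda_0$. For a circle, $\lambda$ and $\alpha$ are evaluated at $r$. For a point, they are evaluated at its distance to the base points. Implicit constants are independent of $\lambda_0$, so they are absorbed by any positive power of $\lambda$. Every length introduced below is comparable to a power of $\lambda$ whose exponent is independent of $\lambda_0$. Recall that $\alpha$ is flat at $0$.

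Put
\[
 s_j=\lambda^{10j}\quad(1\leq j\leq K),\qquad b=\lambda^{10(K+1)}.
\]
On the $j$th great sphere, with the base points removed, choose an antipodally symmetric family of discs of radius $s_j$ by Lemma~\ref{lem:discs}. We call them \emph{cells}. Using a cutoff in each cell, replace the amplitude on its inner half by the linear function with the same $1$-jet at the center. The local $C^2$ norm grows by at most a constant factor, and the $C^1$ change is $O(\lambda^9\alpha)$. Give every sheet the thickness $b$.

Starting with $g_0$, add the sheets one after another. In each cell such that the preceding metric is round on the ball of radius $s_j$ about its center, graft the sheet by \eqref{eq:graft}, with $\bar g_\eps=g_0$ and $W_\eps=\exp(\eps\chi\xi)$. The cutoff equals $1$ on the ball of radius $s_j/4$ and is supported in the ball of radius $s_j/3$. Elsewhere, simply add $2\eps$ times the sheet. The resulting metric equals $g_0$ near the balls $B_i$, where we insert the lenses.

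Let $X^\flat$ be the averaged field of this perturbation. By Lemma~\ref{lem:sheet} and our choices, for small $\lambda_0$,
\begin{equation}\label{eq:flat}
 \begin{aligned}
 |X^\flat-X_{h_1}|&\leq\delta_1/2&&\text{on }\{r\geq r_1/2\},\\
 |X^\flat-X_2|&\leq\delta_2/2&&\text{on }\{r\leq2r_1\},\\
 |X^\flat-X_2|&\lesssim\lambda^8\alpha&&\text{on }\{r\leq3r_0/2\}.
 \end{aligned}
\end{equation}
In the first estimate, the parts of the sheets within $2\lambda_0$ of the base points, where $b$ is not constant, are negligible by flatness.

\begin{definition}
A circle is \emph{good} if it belongs to $\mathcal K_1\cup\mathcal K_2$, or if it is balanced and $0<r\leq r_0$. In the first case all sheets are \emph{active}. In the second, the active sheets are those on $E$ and $E_i'$.
\end{definition}

The ball of radius $\lambda^3$ in $\G$ about a good circle has the following properties, for small $\lambda_0$.
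\begin{itemize}
\item[(G1)] Its circles miss each $B_i$ or meet the core. They stay away from the supports of the inactive sheets, and cross the active ones uniformly transversely, at points $x$ with $\lambda(x)\asymp\lambda$. They cross $E$ away from $\partial E^+$, at points where $\lambda\alpha\leq\alpha(x)\lesssim\alpha$. Also $|X^\flat|\leq\alpha/\lambda$ and $\sum|\oint\xi_jd\chi_j|\leq\alpha/\lambda$.
\item[(G2)] For each active sheet there is a vector $e$ with $|e|\geq\lambda^2\alpha$ and the following property. If the value of a Jacobi field at the crossing point is within $\lambda^3\alpha$ of that of $X^\flat$, then it moves the crossing point with a velocity within $\beta|e|/2$ of $e$. For the sheet on $E$, the analogous statement holds for the value of the Jacobi field itself.
\end{itemize}
On $\mathcal K_1\cup\mathcal K_2$ this follows from \eqref{eq:relative} and \eqref{eq:flat}. On balanced circles it follows from \eqref{eq:V}, \eqref{eq:local} and \eqref{eq:flat}.

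\begin{proposition}\label{prop:good}
Let $z$ be a curve in $\{r>0\}$, defined for $t\geq0$, with $|\dot z-X^\flat(z)|\leq\lambda^3\alpha$. Suppose that $r(z(0))\geq3r_0$, or that $r\leq4r_0$ at all times.

Then $z$ reaches a circle $C$, within $\lambda^3/4$ of a good circle, such that the metric without the lenses is round on the tube of radius $\lambda s_K$ about $C$. In the first case this happens before time $2$.
\end{proposition}

\begin{proof}
In the first case, $z$ reaches $\mathcal K_1\cup\mathcal K_2$ within time $1$, by \eqref{eq:flat}. In the second, Lemma~\ref{lem:balanced} gives a balanced circle. Either it is good, or it lies in $\mathcal C_2$ and $z$ then reaches $\mathcal K_2$.

Near the good circle, the crossing points are $\beta$-curves by (G2), and $|\dot z|$ is at most $O(\lambda^{-3})$ times their speeds. By Lemma~\ref{lem:discs}(a), the crossing point with an active sheet $j$ comes within $s_j/10$ of the center of a cell while $z$ moves by $O(\lambda^{-3}s_j)$. This distance is negligible compared with $s_{j-1}$, and with $\lambda^3$. Treating the sheets in order, we reach a circle that crosses every active sheet within $s_j/5$ of the center of a cell.

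Inductively, the metric obtained from the first $j$ sheets is round on a tube of radius comparable to $s_j$. Indeed, the balls about the two cells crossed on sheet $j$ lie in the preceding tube, so these cells have been grafted. By transversality, the new tube meets the sheet only where the grafting cutoff equals $1$.
\end{proof}

\section{Exclusion of additional simple geodesics}\label{sec:exclusion}

We now modify the metric near $E$. Small lenses in $E^-$ ensure that the holonomy moves points transversely to a suitable great sphere. Needles in $E^+$ reduce the holonomy to a translation. Plates inside the needles replace this translation by a piece of a sphere of revolution.

\subsection{Small lenses}

Put $s=\lambda^{10(K+2)}$ and $\tau=s^4$. Take a family of discs of radius $s$ on $E$ minus the base points, and keep those in $E^-$ at distance at least $\lambda_0$ from its boundary. At each black disc, add a lens of radius $s$, with core radius $s/2$ and delay
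\[
 d=s^3\alpha .
\]
Graft it, with $W_\eps=1$, if the metric is round on the ball of radius $2s$. Otherwise just add its variation. We add nothing at the white discs. By Lemma~\ref{lem:lens}, these lenses change the averaged field by $O(s\alpha)$.

\begin{definition}
A circle is \emph{prepared} if the circles within distance $\tau$ of it have the following properties. They lie within $\lambda^3/2$ of one good circle. They lie in one tube, of radius at least $\lambda s_K/2$ about each of them, on which the metric without lenses is round. They miss each lens or meet its core. Finally, the matrix $\xi$ of \eqref{eq:holonomy} for this tube satisfies
\[
 |\langle\xi,C\rangle|\geq\tau|\xi|>0 .
\]
\end{definition}

\subsection{Needles and plates}

Put $\theta=\lambda^{10}$, choose $j$ with $2^{-j}\leq\theta<2^{1-j}$, and set
\[
 \eta=\theta\kappa^j,\qquad\mu=\theta\eta\tau,\qquad s_0=\theta\mu .
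\]
Take a family of discs of radius $s_0$ on $E$ minus the base points, and keep those in $E^+$. Fix one, with center $x_0$, and evaluate all parameters at $x_0$.

Choose a maximal $\mu$-separated set of prepared circles through $x_0$, oriented to cross $E$ upward there. We call them \emph{types}. There are at most $\mu^{-n}$ types. Let $j'$ be the least integer with $2^{j'}\geq\mu^{-n}$, and assign to each type its own family of discs of generation $j'$. These discs are the \emph{clusters}. Their radius is $R=\kappa^{j'}s_0$. Put
\[
 \ell=\theta R,\qquad w=\eta\ell .
\]
Note that $\ell^2$ and $\mu\ell$ are much smaller than $w$.

Consider a cluster whose type has direction $v_0$ and matrix $\xi$. By (G1), $|\xi|\lesssim\alpha/\lambda^2$. Use gnomonic coordinates at $x_0$, in which great circles are straight lines. Let $y$ be the orthogonal projection to $v_0^\perp$, let $\zeta$ be the linear height function defining $E$, and put $\chi=\chi_0(\zeta/\ell)$. In $v_0^\perp$, take a family of discs of radius $\theta\ell$ and pass to generation $j$. The resulting discs have radius $w$. For each of their centers $y_*$, the cylinder
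\[
 \{|y-y_*|\leq w,\ |\zeta|\leq\ell\}
\]
is a \emph{needle}, provided that its axis meets $E$ in the inner half of the cluster.

Let $o(\zeta)$ be the point of the axis at height $\zeta$, and put $o=o(0)$. For any point $x$, the matrix $\xi-(\xi x)\wedge x$ annihilates $x$. Let $\rho(\zeta)$ be the first-order Taylor polynomial of this matrix along $x=o(\zeta)$. Then
\begin{equation}\label{eq:rho}
 |\rho(\zeta)x|\lesssim|\xi|w\quad\text{on the needle},\qquad
 \int\rho\,d\chi=\xi-(\xi o)\wedge o,
\end{equation}
the second identity because $\chi_0'$ is even. Add the tensor $[-\varphi\rho\,d\chi]$, where $\varphi(y)$ is a cutoff supported in the needle and equal to $1$ for $|y-y_*|\leq w/2$.

The metric is round on a ball containing the needle, since the type is prepared. Graft the tensor, with $\bar g_\eps=g_0$ and $W_\eps=\exp(-\eps\int_{-\ell}^\zeta\rho\,d\chi)$, so that the metric stays round for $|y-y_*|\leq0.45w$. By \eqref{eq:holonomy} and \eqref{eq:rho}, the metric without lenses now has holonomy
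\[
 H_\eps=\exp\bigl(\eps(\xi o)\wedge o+O(\eps^2)\bigr)
\]
along the great circle extending the axis. We take $H_\eps$ with respect to a developing map $D_\eps$ near $o$.

Write $\xi o=c_0N$, where $N$ is a unit vector with $\langle N,v_0\rangle>0$. Since the type is prepared, $c_0\neq0$ and $\langle N,v_0\rangle\geq\tau/2$. The \emph{plate} is the sheet with normal $N$, thickness $\tau w/1000$, and amplitude $c_0(1-\langle o,x\rangle)$, multiplied by a cutoff that equals $1$ within $0.3w$ of $o$ and vanishes beyond $0.4w$. Let $\hat\chi$ be its step function and $\varrho$ the latitude with pole $N$. Within $0.3w$ of $o$, the plate equals
\[
 c_0\,d\hat\chi\,d\varrho-[((\xi o)\wedge o)\,d\hat\chi].
\]
Graft it, with a cutoff equal to $1$ within $w/4$ of $o$, using
\begin{equation}\label{eq:plate}
 \bar g_\eps=g_0+2\eps c_0\,d\hat\chi\,d\varrho,\qquad
 W_\eps=\exp\bigl((1-\hat\chi)\log H_\eps\bigr).
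\end{equation}

This completes the construction. Let $g_\eps$ be the final perturbation and $h$ its variation. At a given point, only boundedly many operations are involved. Each has a scale comparable to a power of $\lambda$ and data of size at most $\alpha$ times a power of $\lambda^{-1}$. The corrections made by grafting are of second order in these data. Hence there are exponents $A_l$ such that, outside the balls $B_i$,
\begin{equation}\label{eq:tame}
 |\nabla^l(g_\eps-g_0)|\lesssim\eps\lambda^{-A_l}\alpha,\qquad
 |\nabla^l(g_\eps-g_0-2\eps h)|\lesssim\eps^2\lambda^{-A_l}\alpha^2 .
\end{equation}
Since $\alpha$ is flat, $g_\eps$ extends smoothly over the base points, and $g_\eps\to g_0$ in $C^\infty$. Outside $B_i$, the difference $g_\eps-g_0$ vanishes to infinite order along $\gamma_i$. Inside $B_i$, the circle $\gamma_i$ is radial. So each $\gamma_i$ is a geodesic of $g_\eps$.

\subsection{The effect on the averaged flow}

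A circle is \emph{on target} if it meets a needle and makes an angle at most $\theta$ with its axis. Such a circle is within $O(\theta)$ of a type, so (G1) and (G2) apply to it. Let $U$ be the union of the needles, and put
\[
 f(C)=\oint_{C\cap U}|d\chi| .
\]

\begin{lemma}\label{lem:error}
If $C$ is not on target, then $|X_h-X^\flat|\lesssim\lambda^7\alpha$. If $C$ is on target, then
\[
 |X_h-X^\flat|\lesssim\lambda^7\alpha+\lambda^{-2}\alpha f(C),
\]
and the value of the Jacobi field $X_h-X^\flat$ at the crossing with $E^+$ is $O(\lambda^7\alpha)$.
\end{lemma}

\begin{proof}
The small lenses have already been estimated. For circles with $r\geq r_0$, the clusters within $3\lambda_0$ of the base points are negligible by flatness, and all other clusters have the same parameters. A circle with $r\leq r_0$ meets at most one cluster. So we may treat the parameters as constant, with $|\xi|\lesssim\alpha/\lambda^2$.

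Apply \eqref{eq:variation} to the needles, with $\tilde\xi=-\varphi\rho$ and a unit Jacobi field $Z$. By \eqref{eq:rho},
\[
 \langle\tilde\xi,\delta C\rangle=\langle\tilde\xi Z,v\rangle+\langle\tilde\xi x,Z'\rangle=O(|\xi|(|Z|+w)),
 \qquad
 \langle d\tilde\xi(Z),C\rangle=O(|\xi||Z|).
\]
Integrate the last term of \eqref{eq:variation} by parts. We have $\langle\tilde\xi,C\rangle=O(|\xi|w)$, and $d\chi(Z)$ has total variation $O(1/\ell)$ along $C$. Therefore the needles contribute
\begin{equation}\label{eq:needle}
 O\Bigl(|\xi|\oint_{C\cap U}|Z|\,|d\chi|+|\xi|\eta\Bigr).
\end{equation}
By \eqref{eq:sheet}, each plate contributes $O(|\xi|w)$. A circle that meets a plate has length at least a constant times $w$ in its needle. So the plates together contribute $O(|\xi|\length(C\cap U))$.

Suppose that $C$ is not on target, and divide it into arcs of length comparable to $\ell$. Each arc meets the needles of at most one cluster. If it does, its projection to $v_0^\perp$ is a segment of length at least a constant times $\theta\ell$. By Lemma~\ref{lem:discs}(c), the arc has length $O(\theta\ell)$ in $U$. On such an arc $\zeta'$ varies by $O(\ell^2)$, and the variations of $\zeta$ over all these arcs add up to $O(\ell)$. Thus $\length(C\cap U)\lesssim\theta$ and $f(C)\lesssim\theta$, which proves the first assertion.

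If $C$ is on target, then $\length(C\cap U)\lesssim\ell$, which gives the second. If $Z$ vanishes at the crossing with $E^+$, then $|Z|\lesssim\ell$ on $C\cap U$, and \eqref{eq:needle} is $O(|\xi|(\ell+\eta))$. The symplectic pairing with such fields $Z$ determines the value of a Jacobi field at that point. This proves the last assertion.
\end{proof}

Thus a needle can strongly change the direction of a circle on target, but it hardly affects the motion of the crossing point. This is why it creates no rest points.

Call a circle $C$ a \emph{crossing circle} if there is a needle such that $C$, suitably oriented, is within $3\mu$ of its type and meets the great sphere of its plate within $w/8$ of $o$.

\begin{proposition}\label{prop:reach}
There is an exponent $A$ with the following property. Let $z$ be a curve in $\{r>0\}$, defined for $t\geq0$, with $|\dot z-X_h(z)|\leq\lambda^A\alpha$. Suppose that $r(z(0))\geq3r_0$, or that $r\leq7r_0/2$ at all times. Then $z$ reaches a crossing circle. In the first case it does so before time $3$.
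\end{proposition}

\begin{proof}
\textit{Step 1: Removing the effect of the needles.}
Suppose that $z$ is on target at some time. By Lemma~\ref{lem:error} and (G2), its crossing point with $E^+$ is a $\beta$-curve of speed at least $\lambda^2\alpha/2$, while $|\dot z|\lesssim\alpha/\lambda^2$. Let $I$ be the following time interval during which the crossing point travels the distance $\theta\ell$. During $I$, the curve $z$ moves by $O(\lambda^{-4}\theta\ell)$.

For each height $|\zeta|\leq\ell$, consider the point of $z(t)$ at that height. The velocity of its projection to $v_0^\perp$ differs from the Jacobi field at the crossing by $O(\theta|\dot z|)$. So this projection is also a $\beta$-curve. By Lemma~\ref{lem:discs}(c), it spends a fraction $O(\theta)$ of $I$ in the needles. Integrating over the height gives $\int_If(z)\,dt\lesssim\theta|I|$.

Cover the times on target by successive intervals of this kind, and replace $z$ on each of them by the geodesic segment in $\G$ with the same endpoints. By Lemma~\ref{lem:error}, the new curve $\tilde z$ satisfies $|\dot{\tilde z}-X^\flat(\tilde z)|\leq\lambda^3\alpha$. Its distance from $z$ is negligible compared with $\tau$.

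\medskip\noindent\textit{Step 2: Reaching a prepared circle.}
Proposition~\ref{prop:good} brings $\tilde z$, and hence $z$, into a round tube with a matrix $\xi$. While $\tilde z$ moves by a further $O(\lambda^{-3}s)$, its crossing point with $E^-$ passes within $s/10$ of a black center and of a white center. By the choice of $\Lambda$, the circle passes through the core of exactly one small lens at the first of these times, and misses all small lenses at the second.

At these times, $J_h(z)$ is the sum of $\langle\xi,z\rangle$, the delays of the lenses crossed, and a term $O(w\alpha/\lambda^2)$ from needles and plates. The delays of the large lenses are the same at both times. For large $A$, the function $J_h$ changes along $z$ by much less than $d$, since $X_h$ preserves it. Hence $|\langle\xi,z\rangle|\geq d/3$ at one of the two times. Now $d\gtrsim\lambda s^3\alpha$, $|\xi|\leq\alpha/\lambda$ and $\tau=s^4$. So at that time all circles within a constant multiple of $\tau$ of $z$ are prepared.

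\medskip\noindent\textit{Step 3: Reaching a plate.}
From now on we follow $z$ itself. By Lemma~\ref{lem:error}, its crossing point with $E^+$ is a $\beta$-curve whether or not $z$ is on target. It passes within $s_0/10$ of the center of a disc of radius $s_0$. While it crosses this disc, $z$ moves by $O(\lambda^{-4}s_0)$, which is much less than $\mu$. So $z$ stays within $3\mu$ of one type, up to orientation, and has the same round tube.

By Lemma~\ref{lem:discs}(b), the crossing point passes within $R/10$ of the center of a cluster of that type. By (a) and (b), its projection $y$ then passes within $w/10$ of the axis $y_*$ of a needle.

By \eqref{eq:holonomy} and Lemma~\ref{lem:error}, the velocity of $y$ is the normal component of $\pm\xi o$, up to a relative error $O(\lambda^4)$. It is therefore nearly parallel to the projection $e$ of $N$ to $v_0^\perp$. So $y$ meets the hyperplane $y_*+e^\perp$ within $w/9$ of $y_*$. At this moment $y-y_*$ is orthogonal to both $v_0$ and $e$, and hence to $N$. The errors in the direction of the circle and in the coordinates are negligible compared with $\tau$, so $z$ is a crossing circle.

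Steps 2 and 3 take time $O(\lambda^7/\alpha)$ after the time given by Proposition~\ref{prop:good}. This proves the time bound.
\end{proof}

\subsection{The crossings}

\begin{proposition}\label{prop:cross}
Suppose that a geodesic of $g_\eps$ makes four consecutive revolutions within $10^{-4}\tau w$ of a crossing circle, apart from its passages through lenses. Then it crosses itself, provided that $\eps$ is small.
\end{proposition}

\begin{proof}
The geodesic meets lenses only through their cores, and all these lenses are exact or grafted. By Lemma~\ref{lem:lens}, outside the lenses it coincides with a geodesic of the metric from which they have been removed. We work with that metric.

Since $\mu\ell$ is much smaller than $w$, the geodesic passes through the round part of one needle and meets no other. It crosses the plate where the grafting cutoff equals $1$. Continue $D_\eps$ from the upper side of the plate around a thin tube about the circle. It returns to the lower side as $H_\eps D_\eps$. By \eqref{eq:plate}, it therefore joins with $W_\eps D_\eps$ to form a single-valued map $\Psi_\eps$ on the tube. This map is close to the identity, and so is an embedding. It carries our metric to $\bar g_\eps$ near $o$, and to $g_0$ along the rest of the tube.

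In the image, the geodesic follows a great circle $C_1$ for a revolution, crosses the plate, and follows a great circle $C_2$ for a revolution. The metric $\bar g_\eps$ is rotationally symmetric about $N$, so $C_1$ and $C_2$ lie in the same great two-sphere through $N$. Let $a$ be the Clairaut constant. The plate changes the longitude by
\[
 \int\Bigl(\sqrt{1+2\eps c_0\,d\hat\chi/d\varrho}-1\Bigr)
 \frac{a\,d\varrho}{\cos\varrho\,\sqrt{\cos^2\varrho-a^2}} .
\]
We have $a\neq0$: by (G2), the normal component of $\xi o$ is at least a constant times $\lambda^4|\xi o|$, so the geodesic is not perpendicular to the plate. As $c_0\neq0$ and $\hat\chi$ is monotone, the integral is small and nonzero.

Hence $C_1\neq C_2$, and these circles meet at two antipodal points, at distance close to $\pi/2$ from $o$. Neither point lies in a small lens. Since the balls $\pm B_i$ are pairwise disjoint, at least one lies outside all $B_i$. The original geodesic crosses itself there.
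\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $\lambda_0$ so small that the preceding results hold. We have seen that $g_\eps\to g_0$ smoothly and that the $\gamma_i$ are geodesics. Consider a geodesic ray not contained in $\Gamma$, and discard its first few revolutions.

\medskip\noindent\textit{Case 1: The ray is at some time tangent to a circle with $r\geq3r_0$.}
Let $z$ be the orbit of $X_h$ starting at this circle. The $\pm\gamma_i$ are zeros of $X_h$, so for $0\leq t\leq4$ all such orbits stay in one compact subset of $\{r>0\}$. On this set, $\tau w$ has a positive lower bound. By \eqref{eq:averaging}, the $k$th revolution of the ray stays within $O(\eps)$ of $z(\eps k)$ for $\eps k\leq4$. Propositions~\ref{prop:reach} and~\ref{prop:cross} give a crossing for all small $\eps$, uniformly in the ray.

\medskip\noindent\textit{Case 2: All its tangent circles have $r<3r_0$.}
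The ray stays near one $\gamma_i$. Let $C_k$ be its tangent circles at successive passages through a fixed transversal, away from $B_i$ and the base points. We have $r(C_k)>0$ by uniqueness of geodesics. The lens in $B_i$ has no effect on this sequence, and contributes a constant to $J_h$. So \eqref{eq:averaging} and \eqref{eq:tame} give, for some exponent $A'$,
\[
 C_{k+1}=C_k+\eps X_h(C_k)+O(\eps^2\lambda^{-A'}\alpha^2).
\]
Outside the lens, the $k$th revolution stays within $O(\eps\lambda^{-A'}\alpha)$ of $C_k$. Let $z$ interpolate linearly between the points $z(\eps k)=C_k$.

Since $\alpha$ is flat, $\lambda^{-l}\alpha$ is bounded on $\{r>0\}$ for every $l$. Thus, for all small $\eps$ and uniformly in $r$, we have $|\dot z-X_h(z)|\leq\lambda^A\alpha$, and the steps are much smaller than $\tau w$. Propositions~\ref{prop:reach} and~\ref{prop:cross} again give a crossing.

\medskip
A simple closed geodesic does not cross itself, so it is one of the $\gamma_i$.
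\end{proof}

The metrics of Theorem~\ref{thm:main} are $1/4$-pinched after rescaling. They give the upper bound in Corollary~\ref{cor:main}, and the lower bound is the theorem of Ballmann, Thorbergsson and Ziller \cite{BTZ}.

\begin{thebibliography}{99}

\bibitem{Ballmann}
W.~Ballmann, Doppelpunktfreie geschlossene Geod\"atische auf kompakten Fl\"achen, \emph{Math. Z.} 161 (1978), 41--46.

\bibitem{BTZ}
W.~Ballmann, G.~Thorbergsson and W.~Ziller, Existence of closed geodesics on positively curved manifolds, \emph{J. Differential Geom.} 18 (1983), 221--252.

\bibitem{Bangert}
V.~Bangert, On the existence of closed geodesics on two-spheres, \emph{Internat. J. Math.} 4 (1993), 1--10.

\bibitem{Besse}
A.~L.~Besse, \emph{Manifolds all of whose geodesics are closed}, Springer, 1978.

\bibitem{Bialy}
M.~Bialy, A remark on the number of invisible directions for a smooth Riemannian metric, arXiv:1305.2736.

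\bibitem{DP}
L.~Dahinden and J.~de Pooter, On the intersections of projected Hamiltonian orbits in cotangent bundles, arXiv:2602.15693.

\bibitem{EL}
P.~Erd\H{o}s and L.~Lov\'asz, Problems and results on 3-chromatic hypergraphs and some related questions, in \emph{Infinite and finite sets}, North-Holland, 1975, 609--627.

\bibitem{Falconer}
K.~J.~Falconer, Sets with prescribed projections and Nikodym sets, \emph{Proc. London Math. Soc.} 53 (1986), 48--64.

\bibitem{Franks}
J.~Franks, Geodesics on $S^2$ and periodic points of annulus homeomorphisms, \emph{Invent. Math.} 108 (1992), 403--418.

\bibitem{FM}
G.~Freitas and M.~Miranda, Simple closed geodesics on the Klein bottle: the sharp lower bound, arXiv:2611.29810.

\bibitem{Grayson}
M.~Grayson, Shortening embedded curves, \emph{Ann. of Math.} 129 (1989), 71--111.

\bibitem{LM}
Q.~Luo and V.~Markovi\'c, Simple geodesics in closed hyperbolic manifolds, arXiv:2608.29761.

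\bibitem{LS}
L.~Lusternik and L.~Schnirelmann, Sur le probl\`eme de trois g\'eod\'esiques ferm\'ees sur les surfaces de genre 0, \emph{C. R. Acad. Sci. Paris} 189 (1929), 269--271.

\bibitem{Moser}
J.~Moser, Regularization of Kepler's problem and the averaging method on a manifold, \emph{Comm. Pure Appl. Math.} 23 (1970), 609--636.

\bibitem{OpenAI}
OpenAI, Infinitely many closed geodesic images on every Riemannian sphere, preprint, September 2026.

\bibitem{Rademacher}
H.-B.~Rademacher, Simple closed geodesics in dimensions $\geq3$, arXiv:2208.03044.

\bibitem{Regge}
T.~Regge, General relativity without coordinates, \emph{Nuovo Cimento} 19 (1961), 558--571.

\bibitem{Wang}
Y.~Wang, A solution to the closed geodesic problem for simply connected manifolds, arXiv:2612.26942.

\bibitem{Weinstein}
A.~Weinstein, Symplectic V-manifolds, periodic orbits of Hamiltonian systems, and the volume of certain Riemannian manifolds, \emph{Comm. Pure Appl. Math.} 30 (1977), 265--271.

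\end{thebibliography}

\end{document}
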